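\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\av}[1]{|#1|_*}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{On the Growth Rates of the Singular Values of WKB Transport Matrices of Arbitrary Rank with Applications to Hitchin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $T_\gamma(t)$ denote parallel transport along a path $\gamma$ in a compact Riemann surface of genus at least two, either for a flat $SL_n(\C)$ connection $\nabla_0+t\varphi$ or for the flat connections that Hitchin's equations attach to a ray of Higgs bundles. We prove that for almost every spectral curve, in every rank and for every path, the singular values of $T_\gamma(t)$ have exact growth rates
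\[
\nu_j(\gamma)=\lim_{t\to\infty}\frac1t\log\sigma_j\big(T_\gamma(t)\big).
\]
These rates depend only on the spectral curve and the path, and they agree for the two kinds of connections. This establishes, for generic spectral curves, the prediction of Katzarkov, Noll, Pandit and Simpson that the spectral curve determines the WKB exponents. As applications, almost every ray in a Hitchin component converges in Parreau's compactification, and along a generic ray each trace function is asymptotic to a constant times one abelian holonomy on the spectral curve, as the work of Gaiotto, Moore and Neitzke predicts.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:intro}

For an $n\times n$ matrix $A$ with distinct eigenvalues $a_1,\dots,a_n$, listed by decreasing real part, every solution of $y'=tAy$ is a combination of the modes $e^{ta_jx}$. As $t\to\infty$, the $j$th singular value of the map $y(0)\mapsto y(1)$ therefore has growth rate $\re a_j$. If $A$ depends on $x$, the rate becomes $\int_0^1\re a_j\,dx$, provided that the real parts stay distinct. Once they cross, an exponentially small coupling between two modes can be amplified until it decides the outcome. It is then unclear whether a growth rate exists at all, and whether the characteristic polynomial of $A$ still determines it. This paper studies these two questions on a compact Riemann surface.

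Let $X$ be such a surface, with genus $g\ge2$ and canonical bundle $K_X$, and let $n\ge2$. A \emph{Higgs bundle} $(E,\varphi)$ will mean a holomorphic bundle $E$ of rank $n$ with trivial determinant, together with a traceless holomorphic $\mathrm{End}(E)$-valued one-form $\varphi$. Write
\[
\det(\lambda-\varphi)=\lambda^n+q_2\lambda^{n-2}+\dots+q_n,\qquad
q=(q_2,\dots,q_n)\in\mathcal B:=\bigoplus_{j=2}^nH^0(X,K_X^j).
\]
The roots $\phi_1,\dots,\phi_n$ of this polynomial are the sheets of the \emph{spectral curve} $\pi:\Sigma\to X$, which lies in $T^*X$ and carries the tautological one-form $\lambda$. We let $X^\circ$ be the set where the roots are distinct, and put $\Sigma^\circ:=\pi^{-1}(X^\circ)$. The isomorphism classes of Higgs bundles with a given $q$ form the \emph{Hitchin fiber} $\mathcal F$.

Two kinds of flat connections with a large parameter are associated with $(E,\varphi)$. A \emph{Riemann--Hilbert family} is a family
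\begin{equation}\label{eq:RH}
\nabla_t=t\varphi+\nabla_0+t^{-1}\psi
\end{equation}
that is flat for all $t>0$. Here $\nabla_0$ is a smooth $SL_n$ connection with $(0,1)$-part $\bar\partial_E$, and $\psi$ is a smooth traceless $\mathrm{End}(E)$-valued $(0,1)$-form. The classical case is that of a holomorphic connection $\nabla_0$ and $\psi=0$. Lengths are measured in any fixed Hermitian metric on $E$. The \emph{Hitchin family} is
\begin{equation}\label{eq:Hit}
\nabla_t=D_{t/2}+\tfrac t2(\varphi+\varphi^*),
\end{equation}
where $D_R$ is the Chern connection of the metric $h_R$ that solves Hitchin's equation $F_{D_R}+R^2[\varphi,\varphi^*]=0$. Adjoints and lengths in \eqref{eq:Hit} are taken in $h_{t/2}$. For either family, $\rho_t$ denotes the monodromy representation, $T_\gamma(t)$ the parallel transport along a piecewise smooth path $\gamma$, and $\sigma_1\ge\dots\ge\sigma_n$ its singular values.

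The \emph{WKB problem} asks for the growth rates of the $\sigma_j$. Katzarkov, Noll, Pandit and Simpson \cite{KNPS1,KNPS2} defined such rates using upper limits and ultrafilters. They conjectured that both kinds of asymptotics are controlled by a single building that depends only on $q$. For generic $q$, this predicts that the rates are true limits and are determined by the spectral curve. The spectral networks of Gaiotto, Moore and Neitzke \cite{GMN1,GMN2} lead to the same prediction.

When $n=2$ the rates are described by the measured foliation of $q_2$; see \cite{Wolf,DDW,Dumas}. When $n\ge3$, Stokes lines can cross and create new ones \cite{BeNeRo}, and the known results are of two types. The first type concerns \emph{noncritical} paths, along which the forms $\re\phi_j$ stay distinct. These are treated in \cite{KNPS1} for Riemann--Hilbert families and by Mochizuki \cite{Moc} for Hitchin families; see also Collier and Li \cite{CL} and Sagman and Smillie \cite{SS}. The second type allows more general paths but needs special spectral curves. Simpson \cite{Sim91} studied a diagonal leading term, the example of \cite{BeNeRo} is worked out in \cite{KNPS1}, and Loftin, Tamburelli and Wolf \cite{LTW} handled rays of cubic differentials in the $SL_3(\R)$ Hitchin component. As far as we know, for a general spectral curve of rank $n\ge3$ and a general path, even the existence of the limits has been open.

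To state our result, suppose that $\Sigma$ is smooth and set
\[
\xi:=-\re\lambda,\qquad
\Gamma:=\mathrm{span}_\Q\Big\{\int_c\xi: c\in H_1(\Sigma,\Z)\Big\}\subset\R,\qquad
m:=(n^2-1)(2g-2).
\]
We call $q$ \emph{generic} if $\Sigma$ is smooth and $\dim_\Q\Gamma=m$. The remaining $q$ form a meager set of measure zero (Appendix~\ref{app:generic}). For $P,Q\in X^\circ$, let $\Gamma_r(P,Q)$ be the set of all numbers
\[
s+\int_{c_1}\xi+\dots+\int_{c_r}\xi ,
\]
where $s\in\Gamma$ and each $c_l$ is a path in $\Sigma$ from a point above $P$ to a point above $Q$. This set is countable because $\xi$ is closed. Finally, let $\mathcal A$ be the $\Q$-algebra of functions on $\mathrm{Hom}(\pi_1X,SL_n(\C))$ generated by the traces $\rho\mapsto\tr\rho(\gamma)$.

\begin{theorem}[Main Result]\label{thm:main}
Let $q$ be generic and let $\gamma$ be a path in $X$ from $P$ to $Q$. There are numbers $\nu_1(\gamma)\ge\dots\ge\nu_n(\gamma)$, depending only on $q$ and $\gamma$, such that for every $(E,\varphi)\in\mathcal F$ and every family \eqref{eq:RH} or \eqref{eq:Hit},
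\[
\lim_{t\to\infty}\frac1t\log\sigma_j\big(T_\gamma(t)\big)=\nu_j(\gamma),\qquad j=1,\dots,n.
\]
If $P,Q\in X^\circ$, then $\nu_1(\gamma)+\dots+\nu_r(\gamma)\in\Gamma_r(P,Q)$ for each $r$. Likewise, for each nonzero $f\in\mathcal A$, the quantity $t^{-1}\log|f(\rho_t)|$ converges to a number $\nu(f)\in\Gamma$ that depends only on $q$ and $f$. For Hitchin families all these limits are uniform on $\mathcal F$.
\end{theorem}

We do not construct the building conjectured in \cite{KNPS1}, and we make no claim for nongeneric $q$. Applications are given in Section~\ref{sec:app}. Section~\ref{sec:proof} derives Theorem~\ref{thm:main} from one main lemma, whose proof occupies Sections~\ref{sec:formula} and~\ref{sec:big}.

\subsection{Some Comments on the Proof of Theorem~\ref{thm:main}}

Parts of our proof resemble the argument by which Faust, Iwen, Saab and Wang \cite{FISW} bounded the singular vectors of powers of a difference matrix. They expand a vector in modes indexed by the roots of a characteristic polynomial, and show that modes with different growth rates cannot cancel. Outside a small exceptional set one mode dominates, so the size of the sum controls each coefficient. The argument works in every order because it needs no explicit formula for the coefficients. This suits the WKB problem, where the coefficients result from a possibly infinite pattern of Stokes jumps. A similar principle appears here in three places.

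First, a flat section is locally a sum of $n$ modes, and up to a factor $e^{o(t)}$ its size is that of the largest one. Second, we expand an isomorphism between two flat bundles in the same way. On a compact surface its norm must be constant, which forces its diagonal terms to dominate. Consequently the monodromy remembers the individual modes, and every period of $\xi$ is a rational combination of growth rates of elements of $\mathcal A$. Third, monomials with different growth rates cannot cancel in a polynomial relation. Since the character variety has dimension $m$, at most $m$ of these growth rates are rationally independent.

For generic $q$ the periods already supply $m$ independent rates, so there is room for no others. All subsequential limits therefore lie in a countable set. They also form an interval, because the parameters range over a connected set. Hence there is only one limit.

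Several ingredients come from elsewhere. Dominant modes of differential systems go back to Perron and Levinson. Valued fields were brought to degenerating representations by Morgan and Shalen \cite{MS}, and we use the ultrafilter construction of \cite{Par,KNPS1}. Lemma~\ref{lm:formula} is a form of the local WKB theorem of \cite{KNPS1,Moc}, which we prove directly because we need it for more general families. Our use of the maximum principle follows the usual uniqueness proof for harmonic maps, and the transport of modes in Section~\ref{sec:big} is a leading-order version of the abelianization in \cite{GMN2}. The count of growth rates is Abhyankar's inequality \cite{Abh}, whose equality case was exploited for $SL_2$ character varieties by March\'e and Simon \cite{MaSi}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Some Applications of Theorem~\ref{thm:main} to Hitchin Systems}\label{sec:app}

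In this section $\nabla_t$ is the Hitchin family.

\subsection{The Leading Term of a Trace Function}

The eigenlines of $\varphi$ form a line bundle on $\Sigma^\circ$. Composing $\nabla_t$ with the eigenprojections gives a connection on this bundle, and we write $\mathcal X_c(t)\in\C^\times$ for its holonomy around a loop $c$. Gaiotto, Moore and Neitzke \cite{GMN1,GMN2} predict that a trace function is a sum of terms, each asymptotic to a multiple of such a holonomy, so that generically a single term dominates. The proof of Theorem~\ref{thm:main} can be refined to give this leading term.

\begin{theorem}\label{thm:lead}
Let $q$ be generic and let $f\in\mathcal A$ be nonzero. There are a loop $c$ in $\Sigma^\circ$, a nonzero algebraic number $\kappa$, and an $\epsilon>0$ such that, uniformly on $\mathcal F$,
\[
f(\rho_t)=\kappa\,\mathcal X_c(t)\big(1+O(e^{-\epsilon t})\big)
\qquad\text{and}\qquad
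|\mathcal X_c(t)|=e^{t\int_c\xi}\big(1+O(e^{-\epsilon t})\big).
\]
In particular, $\nu(f)$ is the period of $\xi$ over an integral cycle.
\end{theorem}

\begin{proof}See Appendix~\ref{app:lead}.\end{proof}

When $f$ is a trace, the prediction also says that $\kappa$ is an integer. We do not prove this.

\subsection{Limits of Rays in Parreau's Compactification}

For $M\in SL_n(\C)$, let $\ell(M)\in\R^n$ list the logarithms of the moduli of its eigenvalues in decreasing order. Parreau \cite{Par} compactifies the character variety by the projective classes of the functions $\gamma\mapsto\ell(\rho(\gamma))$. On Teichm\"uller space this gives Thurston's compactification, in which the rays of quadratic differentials converge by a theorem of Wolf \cite{Wolf}.

\begin{corollary}\label{cor:rays}
Let $q$ be generic. There is a nonzero function $\ell_q:\pi_1X\to\R^n$ such that $t^{-1}\ell(\rho_t(\gamma))\to\ell_q(\gamma)$ for each $\gamma$, uniformly on $\mathcal F$. Thus all rays through $\mathcal F$ converge to the same point of Parreau's boundary. In particular, almost every ray converges in the $SL_n(\R)$ Hitchin component, which is parametrized by $\mathcal B$ \cite{Hit92}.
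\end{corollary}

\begin{proof}
Let $f_1,f_2,\dots\in\mathcal A$ be the elementary symmetric functions of the eigenvalues of $\wedge^r\rho(\gamma)$. Up to factors depending only on $n$, the spectral radius of this matrix is $\max_j|f_j(\rho)|^{1/j}$. Its logarithm is the sum of the first $r$ entries of $\ell(\rho(\gamma))$, so Theorem~\ref{thm:main} gives the convergence.

If $\ell_q$ vanished, every trace would have $\nu\le0$, and would stay bounded by Theorem~\ref{thm:lead}. Then $\rho_t$ would remain in a compact subset of the character variety. This variety is homeomorphic to the moduli space of Higgs bundles \cite{Sim94}, and $(E,t\varphi/2)$ leaves every compact subset of the latter, a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the Main Result (Theorem~\ref{thm:main})}\label{sec:proof}

From now on a generic $q$ and a Riemannian metric on $X$ are fixed. On a disc in $X^\circ$, the symbol $u_j$ denotes a primitive of $-\re\phi_j$. The $u_j$ are harmonic, and $u_i-u_j$ has no critical points when $i\ne j$. For $I\subset[n]:=\{1,\dots,n\}$ we write $u_I:=\sum_{j\in I}u_j$ and $e_I:=\bigwedge_{j\in I}e_j$. We will use the following known facts.

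\begin{enumerate}
\item[(F1)] The curve $\Sigma$ is connected and has genus $n^2(g-1)+1$. Each $(E,\varphi)\in\mathcal F$ is stable, and is the direct image of a line bundle on $\Sigma$ whose restriction to $\Sigma^\circ$ is the eigenline bundle. This identifies $\mathcal F$ with a fiber of the norm map $\mathrm{Pic}(\Sigma)\to\mathrm{Pic}(X)$, which is a translate of a connected subtorus of $\mathrm{Jac}(\Sigma)$ \cite{Hit87b,BNR}.
\item[(F2)] The metric $h_R$, normalized to have determinant one, exists, is unique, and depends continuously in $C^\infty$ on $R>0$ and $(E,\varphi)\in\mathcal F$. For every $\zeta\in\C^\times$ the connection
\begin{equation}\label{eq:twistor}
D_R+R(\zeta^{-1}\varphi+\zeta\varphi^*)
\end{equation}
is flat \cite{Hit87a,Sim88,Sim94}.
\item[(F3)] For $R\ge1$ we have $|\varphi|_{h_R}\le C$ on $X$. Near each point of $X^\circ$, and for large $R$, the eigenprojections $\Pi_j$ of $\varphi$ satisfy
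\[
|\Pi_j-\Pi_j^*|_{h_R}+|D_R\Pi_j|_{h_R}\le Ce^{-\epsilon R}.
\]
The constants do not depend on $(E,\varphi)\in\mathcal F$ \cite[Section 2]{Moc}.
\item[(F4)] The $SL_n(\C)$ character variety of $\pi_1X$ is irreducible of dimension $m$ \cite{Sim94}, and finitely many traces generate its coordinate ring \cite{Pro}. Thus $\mathcal A$ is a finitely generated domain of transcendence degree $m$ over $\Q$.
\end{enumerate}

The next definition isolates what our two kinds of families have in common. We usually omit the index $k$.

\begin{definition}\label{def:adm}
Let $(E_k,\nabla_k,h_k)$ be flat $SL_n(\C)$ bundles on $X$ with Hermitian metrics, and let $t_k\to\infty$. The sequence is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] There is a $C$ such that $\|T_\gamma\|\le\exp(Ct\cdot\mathrm{length}(\gamma))$ for all $k$ and all paths $\gamma$.
\item[(A2)] Each point of $X^\circ$ lies in a disc carrying frames of the $E_k$, whose Gram matrices and their inverses are uniformly bounded, in which flat sections solve
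\begin{equation}\label{eq:ode}
dy=\big(t\diag(du_j)+\sqrt{-1}\,\diag(\alpha_j)+B\big)y .
\end{equation}
Here the $\alpha_j$ are real one-forms of any size, and $\sup|B|=o(t)$.
\end{enumerate}
\end{definition}

The main lemma restricts the possible growth rates of such a sequence.

\begin{lm}\label{lm:big}
Consider an admissible sequence, a path $\gamma$ with endpoints $P,Q\in X^\circ$, an $r\in[n]$, and a nonzero $f\in\mathcal A$. Every subsequential limit in $[-\infty,\infty]$ of
\begin{equation}\label{eq:quant}
\frac1t\log\big(\sigma_1(T_\gamma)\cdots\sigma_r(T_\gamma)\big),
\qquad\text{respectively}\qquad \frac1t\log|f(\rho)|,
\end{equation}
belongs to $\Gamma_r(P,Q)$, respectively $\Gamma$.
\end{lm}

\begin{proof}See Sections~\ref{sec:formula} and~\ref{sec:big}.\end{proof}

By a \emph{connected family} we mean a topological space $S$ of quadruples $(E,\nabla,h,t)$ with three properties. The functions $t$, $\sigma_j(T_\gamma)$ and $f(\rho)$ are continuous on $S$. The set $S_k:=\{t\ge k\}$ is nonempty and connected for all large $k$. Every sequence in $S$ with $t\to\infty$ has an admissible subsequence.

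\begin{corollary}\label{cor:conn}
On a connected family, each quantity in \eqref{eq:quant} converges uniformly to a constant as $t\to\infty$.
\end{corollary}

\begin{proof}
Call the quantity $\Phi:S\to[-\infty,\infty]$. For large $k$ the sets $\overline{\Phi(S_k)}$ are nested nonempty compact intervals, so their intersection is a nonempty interval. Each of its points is the limit of $\Phi$ along an admissible sequence. By Lemma~\ref{lm:big} the intersection is a countable subset of $\R$, and hence is a single point.
\end{proof}

It remains to link all the families in Theorem~\ref{thm:main} to one another.

\begin{lm}\label{lm:families}
\begin{enumerate}
\item[(i)] The Hitchin families of all $(E,\varphi)\in\mathcal F$ together form a connected family.
\item[(ii)] For fixed $(E,\varphi)$, the connections \eqref{eq:twistor} with $R\ge1$ and $0<\zeta\le1$ form a connected family, with $h=h_R$ and $t=R(\zeta^{-1}+\zeta)$.
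\item[(iii)] Any two Riemann--Hilbert families with the same $(E,\varphi)$ and the same metric lie, for large $t$, in one connected family.
\end{enumerate}
\end{lm}

\begin{proof}See Appendix~\ref{app:families}.\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
Suppose first that $P,Q\in X^\circ$. By Corollary~\ref{cor:conn} and Lemma~\ref{lm:families}(i), the quantities \eqref{eq:quant} converge for Hitchin families, uniformly on $\mathcal F$, to constants. Lemma~\ref{lm:big} places these constants in $\Gamma_r(P,Q)$ and $\Gamma$.

The family in (ii) contains the Hitchin family as its edge $\zeta=1$. Its edge $R=1$ is the Riemann--Hilbert family with $\nabla_0=D_1$ and $\psi=\varphi^*$, taken at the parameter $\zeta^{-1}=t+o(1)$. This Riemann--Hilbert family therefore has the same limits. By (iii), so does every other one, since the choice of a fixed metric does not affect them. Subtracting the limits for consecutive values of $r$ gives the $\nu_j(\gamma)$.

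Finally, by (A1), prolonging $\gamma$ by a piece of length $\delta$ changes $t^{-1}\log\sigma_j$ by at most $C\delta$, uniformly on $\mathcal F$ in the Hitchin case. Letting $\delta\to0$ extends the result to endpoints outside $X^\circ$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Toward the Proof of Lemma~\ref{lm:big}: A Formula for the Norms of Flat Sections}\label{sec:formula}

Fix an admissible sequence. We first find local modes that do not cancel.

\begin{lm}\label{lm:formula}
Each $x_0\in X^\circ$ has a neighborhood $U$ with bases $e_1,\dots,e_n$ of flat sections of the $E_k$ such that
\begin{equation}\label{eq:formula}
\Big|\sum_ja_je_j(x)\Big|=e^{o(t)}\max_j|a_j|e^{tu_j(x)},
\end{equation}
uniformly for $x\in U$ and $a\in\C^n$.
\end{lm}

\begin{proof}
We work in a coordinate disc, and may measure lengths in the Euclidean norm of the frame in (A2). The covectors $du_j(x_0)$ are distinct, so after relabeling there is a direction $v$ with $du_1(v)>\dots>du_n(v)$. Put $x_\pm:=x_0\pm\delta v$. If $\delta$ and then $U$ are small enough, there is a $b>0$ such that $\dot u_j-\dot u_{j+1}\ge b$ along $[x_-,x]$ and $[x,x_+]$ for all $x\in U$. Here dots denote derivatives in arc length. Rescaling the $e_j$ changes the constants of integration, so we may assume that $u_j(x_-)=0$.

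By \eqref{eq:ode}, on these segments every nonzero flat section $w$ of $\wedge^rE$ satisfies
\begin{equation}\label{eq:energy}
t\sum_{j>n-r}\dot u_j-o(t)\le\frac{d}{ds}\log|w|\le t\sum_{j\le r}\dot u_j+o(t).
\end{equation}
The upper rate is attained on $[x_-,x_+]$. To see this write $w=(w_0,w_1)$, where $w_0$ is the coordinate indexed by $[r]$, and start from $(1,0)$. At any point where $|w_1|=|w_0|$, the derivative of $\log(|w_1|/|w_0|)$ is at most $-bt+o(t)<0$. Thus $|w_1|\le|w_0|$ throughout, and $\log|w_0|$ has derivative $t\dot u_{[r]}+o(t)$. As this holds for each $r$, the transport from $x_-$ to $x_+$ has singular values $e^{tu_j(x_+)+o(t)}$.

Let the $e_j$ be the flat sections whose values at $x_-$ are the right singular vectors of this transport. They are orthogonal at both $x_-$ and $x_+$, so
\begin{equation}\label{eq:wedge}
|e_I|=e^{tu_I+o(t)}
\end{equation}
holds at these two points for every $I$. If $I=\{1,\dots,j\}$ or $I=\{j,\dots,n\}$, then \eqref{eq:wedge} also holds at each $x\in U$. Indeed, \eqref{eq:energy} on $[x_-,x]$ gives one of the two inequalities, and \eqref{eq:energy} on $[x,x_+]$ gives the other.

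The Hadamard--Fischer inequality for Gram determinants states that
\[
|e_j|\,|e_{[n]}|\le|e_{\{1,\dots,j\}}|\,|e_{\{j,\dots,n\}}|.
\]
Hence $|e_j|\le e^{tu_j+o(t)}$ on $U$, which is the upper bound in \eqref{eq:formula}. For the lower bound, wedge the sum with all the $e_i$ other than $e_j$. This gives
\[
|a_j|\,|e_{[n]}|\le\Big|\sum_ia_ie_i\Big|\prod_{i\ne j}|e_i|,
\]
and \eqref{eq:wedge} with $I=[n]$ finishes the proof.
\end{proof}

\subsection{Passing to the Limit in \eqref{eq:formula}}

A \emph{valued field} will mean a field containing $\Q$, with a real-valued ultrametric absolute value $\av{\cdot}$ that equals one on $\Q^\times$.

\begin{definition}\label{def:sys}
A \emph{$q$-system} over a valued field $F$ is a local system $V$ of $n$-dimensional $F$-vector spaces on $X$, with norms $N_x$ on $V_x$ for $x\in X^\circ$, such that the following hold.
\begin{enumerate}
\item[(S1)] Near each point of $X^\circ$ there are primitives $u_j$ and a flat basis $e_1,\dots,e_n$, called a \emph{split basis}, with
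\[
N_x\Big(\sum_ja_je_j\Big)=\max_j\av{a_j}\,e^{u_j(x)} .
\]
\item[(S2)] Near each point of $X\setminus X^\circ$, the norms $N_x$ are uniformly equivalent to the maximum norm in some flat basis.
\end{enumerate}
\end{definition}

If a linear map has matrix $(M_{ij})$ in split bases, with primitives $u_j$ at the source and $u_i'$ at the target, then its operator norm is the largest of its \emph{weighted entries} $\av{M_{ij}}\,e^{u_i'-u_j}$. Comparisons between such norms are thus inequalities for the absolute values of matrix entries. In particular, two split bases define the same norm after any isometric extension of $F$, and (S2) is preserved as well. So scalar extensions of $q$-systems are $q$-systems. In the same way, $N_x(\sum a_Ie_I):=\max\av{a_I}\,e^{u_I(x)}$ defines a norm on $\wedge^rV_x$ that does not depend on the split basis.

Our admissible sequence produces a $q$-system as follows. Fix a nonprincipal ultrafilter $\omega$ on the indices $k$. For a complex sequence $a$ with $|a_k|^{1/t_k}$ bounded, put
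\[
\av a:=\lim_\omega|a_k|^{1/t_k}.
\]
These sequences, modulo those with $\av a=0$, form a valued field $F$ that contains $\C$ as the constant sequences. Define $V_x$ in the same way from sequences $v_k\in(E_k)_x$, with $N_x(v):=\lim_\omega|v_k|^{1/t_k}$. Orthonormal bases identify $V_x$ with $F^n$ and $N_x$ with the maximum norm. By (A1), parallel transport passes to the limit and (S2) holds. Lemma~\ref{lm:formula} gives (S1).

The traces of the monodromy of $V$ are the classes of the sequences $\tr\rho_k(\gamma)$. Moreover, if $T$ is the transport of $V$ along a path $\gamma$ with endpoints in $X^\circ$, then \eqref{eq:formula} gives
\begin{equation}\label{eq:normT}
\lim_\omega\frac1t\log\big(\sigma_1(T_\gamma)\cdots\sigma_r(T_\gamma)\big)=\log\|\wedge^rT\|.
\end{equation}

\subsection{Additional Properties of the Limiting Norms}

For nonzero vectors write $v\sim v'$ if $N_x(v-v')<N_x(v)$, and for nonzero scalars write $a\sim a'$ if $\av{a-a'}<\av a$. These are equivalence relations, and they mean that the two sides have the same leading term. Below we use that a nonpositive harmonic function on a disc is either zero or everywhere negative. We also use that a subharmonic function which is bounded above near a puncture extends subharmonically across it.

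\begin{lm}\label{lm:rigid}
Let $V$ and $V'$ be $q$-systems over the same valued field $F$.
\begin{enumerate}
\item[(a)] If $(e_j)$ and $(e_j')$ are split bases of $V$ on a disc, then there are $a_j\in F^\times$ with $e_j'\sim a_je_j$ at every point of the disc.
\item[(b)] The local system $V$ is irreducible.
\item[(c)] Every isomorphism of local systems $\Theta:V\to V'$ multiplies all norms by one constant. In particular, it takes split bases to split bases.
\end{enumerate}
\end{lm}

\begin{proof}
(a) Write $e_j'=\sum_iM_{ij}e_i$, so that $\max_i\av{M_{ij}}\,e^{u_i-u_j'}=1$ on the disc. If $i\ne j$ and $M_{ij}\ne0$, the logarithm of the $i$th term is harmonic, nonpositive and nonconstant. It is therefore negative, and $e_j'\sim M_{jj}e_j$.

Let $p\in\Sigma^\circ$ be the point above $x$ on the $j$th sheet. We call $v\in V_x$ a \emph{mode at $p$} if $v\sim ae_j$ for some $a\in F^\times$. By (a), this notion does not depend on the split basis.

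(b) Let $W\subset V$ be a local subsystem of rank $r\ge1$, and let $w=\sum a_Ie_I$ be a local flat generator of $\wedge^rW$. The function
\[
H(x):=\log N_x(w)=\max_I\big(\log\av{a_I}+u_I(x)\big)
\]
is subharmonic, and by (S2) it extends subharmonically across $X\setminus X^\circ$. Another choice of $w$ changes $H$ by a constant. Thus $d^cH$ is a globally defined current, and the nonnegative measure $dd^cH$ has total mass zero by Stokes' theorem. So $H$ is harmonic.

It follows that an index set $I$ which attains the maximum at one point of a disc in $X^\circ$ attains it on the whole disc. Since $a_I\neq0$, there is a basis of $W$ of the form
\[
w_i=e_i+\sum_{j\notin I}b_{ij}e_j,\qquad i\in I,
\]
where $b_{ij}=\pm a_{(I\setminus\{i\})\cup\{j\}}/a_I$. The maximality of $I$ gives $\av{b_{ij}}\,e^{u_j-u_i}\le1$ on the disc, and as in (a) the inequality is strict. Hence $w_i\sim e_i$, and every nonzero vector of $W_x$ is equivalent to a combination of the $e_i$ with $i\in I$. Therefore $W_x$ contains a mode on the $j$th sheet exactly when $j\in I$. The set of $p$ at which $W$ contains a mode is thus nonempty, open and closed in the connected surface $\Sigma^\circ$. We conclude that $r=n$.

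(c) The function $\log\|\Theta\|_x$ is locally a maximum of finitely many harmonic functions, and it is bounded above by (S2). It extends to a subharmonic function on the compact surface $X$, so $\|\Theta\|_x$ is a constant $\theta>0$. As in (a), all off-diagonal weighted entries of $\Theta$ are smaller than $\theta$. The diagonal ones are locally constant, and at least one equals $\theta$.

The $j$th diagonal weighted entry equals $\theta$ exactly when $N'_x(\Theta v)=\theta N_x(v)$ for the modes $v$ on the $j$th sheet. This condition does not involve the bases, so it defines a nonempty, open and closed subset of $\Sigma^\circ$. Hence all diagonal weighted entries equal $\theta$. The ultrametric inequality now gives $N'_x(\Theta v)=\theta N_x(v)$ for every $v$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Proof of Lemma~\ref{lm:big}}\label{sec:big}

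Let $V$ be the $q$-system over $F$ obtained from an admissible sequence and an ultrafilter. Evaluation on the monodromies $\rho_k$ is a ring homomorphism $\mathcal A\to F$. Let $K\subset F$ be the field generated by its image, and put
\[
\Lambda:=\mathrm{span}_\Q\{\log\av a:a\in K^\times\}.
\]
We call $y\in F^\times$ \emph{intrinsic} if $\iota_1(y)\sim\iota_2(y)$ whenever $\iota_1,\iota_2:F\to F'$ are isometric embeddings into a valued field that agree on $K$. Informally, the leading term of such a $y$ is determined by the traces. The intrinsic elements form a group containing $K^\times$. Lemma~\ref{lm:big} follows from two statements about them.

\begin{lm}\label{lm:intrinsic}
\begin{enumerate}
\item[(a)] For each loop $c$ in $\Sigma^\circ$ there is an intrinsic element $X_c$ with $\log\av{X_c}=\int_c\xi$.
\item[(b)] Let $T$ be the transport of $V$ along a path from $P\in X^\circ$ to $Q\in X^\circ$, and let $r\in[n]$. There are paths $c_1,\dots,c_r$ in $\Sigma^\circ$ from points above $P$ to points above $Q$, and an intrinsic element $Y$, with
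\[
\log\av Y=\log\|\wedge^rT\|-\sum_{l=1}^r\int_{c_l}\xi .
\]
\end{enumerate}
\end{lm}

\begin{lm}\label{lm:cancel}
If $y$ is intrinsic, then there are $a_0,\dots,a_d\in K$ with
\begin{equation}\label{eq:cancel}
\Big|\sum_ja_jy^j\Big|_*<\max_j\av{a_jy^j}.
\end{equation}
Consequently $\log\av y\in\Lambda$.
\end{lm}

\begin{proof}[\textbf{Proof of Lemma~\ref{lm:big}}]
After passing to a subsequence, it suffices to consider limits along $\omega$. Every class in $H_1(\Sigma,\Z)$ is represented by a loop in $\Sigma^\circ$, so Lemmas~\ref{lm:intrinsic}(a) and~\ref{lm:cancel} give $\Gamma\subset\Lambda$.

Suppose that $a_1,\dots,a_s\in K^\times$ and that the numbers $\log\av{a_i}$ are linearly independent over $\Q$. Then distinct monomials in the $a_i$ have distinct absolute values. In any nonzero rational polynomial in the $a_i$ one term dominates, so the value of the polynomial is not zero. Thus the $a_i$ are algebraically independent. Using genericity on the left and (F4) on the right, we obtain
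\begin{equation}\label{eq:count}
m=\dim_\Q\Gamma\le\dim_\Q\Lambda\le\mathrm{trdeg}_\Q K\le m .
\end{equation}
Hence $\Lambda=\Gamma$. Moreover the map $\mathcal A\to F$ is injective, because a quotient of $\mathcal A$ by a nonzero prime ideal has transcendence degree less than $m$. So a nonzero $f\in\mathcal A$ has its image in $K^\times$, and $\lim_\omega t^{-1}\log|f(\rho)|\in\Gamma$.

Finally, Lemmas~\ref{lm:intrinsic}(b) and~\ref{lm:cancel} show that $\log\|\wedge^rT\|\in\sum_l\int_{c_l}\xi+\Gamma$. By \eqref{eq:normT}, this is the remaining assertion.
\end{proof}

\subsection{Supporting Lemmas}

We need the following standard amalgamation property.

\begin{lm}\label{lm:amalg}
Let $j_1,j_2:K'\to F$ be isometric embeddings of valued fields. There are a valued field $F'$ and isometric embeddings $\iota_1,\iota_2:F\to F'$ with $\iota_1j_1=\iota_2j_2$.
\end{lm}

\begin{proof}
We may complete both fields. The completed tensor product of the two copies of $F$ over $K'$ is a nonzero commutative Banach ring \cite{Gru}, so it has a bounded multiplicative seminorm \cite[Theorem 1.2.1]{Ber}. On each copy of $F$ this seminorm is at most the absolute value. Applying this to inverses shows that it equals the absolute value. Take $F'$ to be the fraction field of the quotient by the kernel of the seminorm.
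\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lm:intrinsic}}]
We first define a transport of modes. Where a split basis is available, move the class of the mode $ae_j$ along the $j$th sheet by keeping $a$ constant. By Lemma~\ref{lm:rigid}(a), the result does not depend on the split basis. Concatenating such steps along a path $c$ in $\Sigma^\circ$ gives a map $\tau_c$ between classes of modes at its endpoints. This map commutes with scalars, and by (S1) it multiplies norms by $\exp\int_c\xi$. If $c$ is a loop, then $\tau_c$ is multiplication by some $X_c\in F^\times$, which is unique up to $\sim$ and satisfies $\log\av{X_c}=\int_c\xi$.

To define $Y$, choose split bases $(e_j)$ at $P$ and $(e_i')$ at $Q$. Let $T_{IJ}$ be an $r\times r$ minor of $T$ that gives a largest weighted entry of $\wedge^rT$, where $I=\{i_1<\dots<i_r\}$ and $J=\{j_1<\dots<j_r\}$. Since $\Sigma^\circ$ is connected, there are paths $c_l$ from sheet $j_l$ above $P$ to sheet $i_l$ above $Q$. Choose $x_l\in F^\times$ such that $\tau_{c_l}$ takes the class of $e_{j_l}$ to that of $x_le'_{i_l}$, and set
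\[
Y:=\frac{T_{IJ}}{x_1\cdots x_r}.
\]
We have $\log\av{x_l}=\int_{c_l}\xi+u_{j_l}(P)-u'_{i_l}(Q)$, so $Y$ has the required absolute value.

With $I$, $J$ and the $c_l$ fixed, the class of $Y$ does not depend on the split bases. Indeed, by Lemma~\ref{lm:rigid}(a), a change of split basis consists of a rescaling of the basis vectors and a map $\mathrm{Id}+M$ with $\|M\|<1$. The rescaling preserves the weighted entries, and multiplies $T_{IJ}$ and $x_1\cdots x_r$ by the same factor. The map $\mathrm{Id}+M$ preserves the classes of the $x_l$. It changes the matrix of $\wedge^rT$ by one of strictly smaller norm, so it also preserves the class and the maximality of $T_{IJ}$.

Now let $\iota_1,\iota_2:F\to F'$ be isometric embeddings that agree on $K$, and let $V_1,V_2$ be the corresponding scalar extensions of $V$. Their monodromy representations have the same traces, and both are irreducible by Lemma~\ref{lm:rigid}(b). In characteristic zero, such representations are isomorphic. By Lemma~\ref{lm:rigid}(c), the resulting isomorphism $V_1\to V_2$ takes split bases to split bases. The two constructions above therefore give the same classes for $V_1$ and $V_2$. For $V_i$ they give the classes of $\iota_i(X_c)$ and $\iota_i(Y)$. Hence $X_c$ and $Y$ are intrinsic.
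\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lm:cancel}}]
Suppose that \eqref{eq:cancel} never holds, so that $\av{\sum a_jy^j}=\max\av{a_jy^j}$ for all coefficients in $K$. Then $y$ is transcendental over $K$, and the substitution $y\mapsto-y$ is an isometric automorphism of $K(y)$ that fixes $K$. Apply Lemma~\ref{lm:amalg} to the inclusion $K(y)\subset F$ and to its composition with this automorphism. We obtain embeddings $\iota_1,\iota_2$ that agree on $K$ and satisfy $\iota_1(y)=-\iota_2(y)$. Since $\av2=1$, these two elements are not equivalent, and $y$ is not intrinsic. This proves \eqref{eq:cancel}.

A sum with a single largest term has the absolute value of that term. So \eqref{eq:cancel} forces $\av{a_iy^i}=\av{a_jy^j}\ne0$ for some $i\ne j$. Hence $\log\av y=(i-j)^{-1}\log\av{a_j/a_i}\in\Lambda$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
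\begin{thebibliography}{99}\small
\bibitem{Abh} S.~Abhyankar. On the valuations centered in a local domain. \emph{Amer. J. Math.} 78, 1956.
\bibitem{BNR} A.~Beauville, M.~S. Narasimhan, and S.~Ramanan. Spectral curves and the generalised theta divisor. \emph{J. Reine Angew. Math.} 398, 1989.
\bibitem{BeNeRo} H.~L. Berk, W.~M. Nevins, and K.~V. Roberts. New Stokes' line in WKB theory. \emph{J. Math. Phys.} 23, 1982.
\bibitem{Ber} V.~G. Berkovich. \emph{Spectral Theory and Analytic Geometry over Non-Archimedean Fields}. Amer. Math. Soc., 1990.
\bibitem{CL} B.~Collier and Q.~Li. Asymptotics of Higgs bundles in the Hitchin component. \emph{Adv. Math.} 307, 2017.
\bibitem{DDW} G.~Daskalopoulos, S.~Dostoglou, and R.~Wentworth. On the Morgan--Shalen compactification of the $SL(2,\C)$ character varieties of surface groups. \emph{Duke Math. J.} 101, 2000.
\bibitem{Dumas} D.~Dumas. Holonomy limits of complex projective structures. \emph{Adv. Math.} 315, 2017.
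\bibitem{FISW} T.~Faust, M.~Iwen, R.~Saab, and R.~Wang. On the $\ell^\infty$-norms of the singular vectors of arbitrary powers of a difference matrix with applications to Sigma-Delta quantization. arXiv preprint, 2021.
\bibitem{GMN1} D.~Gaiotto, G.~W. Moore, and A.~Neitzke. Wall-crossing, Hitchin systems, and the WKB approximation. \emph{Adv. Math.} 234, 2013.
\bibitem{GMN2} D.~Gaiotto, G.~W. Moore, and A.~Neitzke. Spectral networks. \emph{Ann. Henri Poincar\'e} 14, 2013.
\bibitem{Gru} L.~Gruson. Th\'eorie de Fredholm $p$-adique. \emph{Bull. Soc. Math. France} 94, 1966.
\bibitem{Hit87a} N.~J. Hitchin. The self-duality equations on a Riemann surface. \emph{Proc. London Math. Soc.} 55, 1987.
\bibitem{Hit87b} N.~J. Hitchin. Stable bundles and integrable systems. \emph{Duke Math. J.} 54, 1987.
\bibitem{Hit92} N.~J. Hitchin. Lie groups and Teichm\"uller space. \emph{Topology} 31, 1992.
\bibitem{KNPS1} L.~Katzarkov, A.~Noll, P.~Pandit, and C.~Simpson. Harmonic maps to buildings and singular perturbation theory. \emph{Comm. Math. Phys.} 336, 2015.
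\bibitem{KNPS2} L.~Katzarkov, A.~Noll, P.~Pandit, and C.~Simpson. Constructing buildings and harmonic maps. In \emph{Algebra, Geometry, and Physics in the 21st Century}, Progr. Math. 324, 2017.
\bibitem{LTW} J.~Loftin, A.~Tamburelli, and M.~Wolf. Limits of cubic differentials and buildings. arXiv preprint, 2022.
\bibitem{MaSi} J.~March\'e and C.-L. Simon. Automorphisms of character varieties. \emph{Ann. H. Lebesgue} 4, 2021.
\bibitem{Moc} T.~Mochizuki. Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces. \emph{J. Topol.} 9, 2016.
\bibitem{MS} J.~W. Morgan and P.~B. Shalen. Valuations, trees, and degenerations of hyperbolic structures, I. \emph{Ann. of Math.} 120, 1984.
\bibitem{Par} A.~Parreau. Compactification d'espaces de repr\'esentations de groupes de type fini. \emph{Math. Z.} 272, 2012.
\bibitem{Pro} C.~Procesi. The invariant theory of $n\times n$ matrices. \emph{Adv. Math.} 19, 1976.
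\bibitem{SS} N.~Sagman and P.~Smillie. Local asymptotics for Hitchin's equations and high energy harmonic maps. arXiv preprint, 2025.
\bibitem{Sim88} C.~Simpson. Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization. \emph{J. Amer. Math. Soc.} 1, 1988.
\bibitem{Sim91} C.~Simpson. \emph{Asymptotic Behavior of Monodromy}. Lecture Notes in Math. 1502, Springer, 1991.
\bibitem{Sim94} C.~Simpson. Moduli of representations of the fundamental group of a smooth projective variety II. \emph{Publ. Math. IH\'ES} 80, 1994.
\bibitem{Wolf} M.~Wolf. The Teichm\"uller theory of harmonic maps. \emph{J. Differential Geom.} 29, 1989.
\end{thebibliography}

\appendix
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proving that Almost Every Spectral Curve is Generic}\label{app:generic}

The curve $\Sigma$ is smooth for $q$ outside a proper algebraic subset of $\mathcal B$ \cite{Hit87b}. We recall the standard fact that the periods of $\xi$ are local coordinates near such a $q$. The full preimages of cycles on $X$ span a subspace of $H_1(\Sigma,\Q)$ of dimension $2g$. Let $Z\subset H^1(\Sigma,\R)$ be its annihilator. By (F1) and Riemann--Roch, $\dim Z=m=\dim_\R\mathcal B$. Since $\sum_j\phi_j=0$, the class $[\xi]$ lies in $Z$.

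In a local coordinate write $\lambda=y\,dx$, and let $p(x,y)=0$ be the equation of $\Sigma$. A variation $\dot q$ changes the periods of $\lambda$ at the rate given by the periods of $-\dot p\,dx/\partial_yp$. This one-form is holomorphic because $\Sigma$ is smooth. It is nonzero when $\dot q\ne0$, because $\dot p$ has degree less than $n$ in $y$. A nonzero holomorphic one-form has a period with nonzero real part. Hence $q\mapsto[\xi]\in Z$ is a local diffeomorphism.

Finally, $\dim_\Q\Gamma<m$ holds exactly when $[\xi]$ lies in one of the countably many rational hyperplanes of $Z$. These form a meager null set.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Lemma~\ref{lm:families}}\label{app:families}

We begin with two sources of admissible sequences.

\medskip\noindent\textbf{Case 1.} Suppose that $(E,\varphi)$ is fixed, that the metrics range over a $C^1$-compact set, and that $\nabla-t\varphi-D_1$ is uniformly bounded. Then (A1) follows from Gronwall's inequality. In a fixed local frame of eigenvectors of $\varphi$, (A2) holds with $\alpha_j=-t\,\mathrm{Im}\,\phi_j$ and $B=O(1)$.

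\medskip\noindent\textbf{Case 2.} Suppose that the connections are of the form \eqref{eq:twistor}, with $R\to\infty$, $0<\zeta\le1$, $t=R(\zeta^{-1}+\zeta)$ and arbitrary $(E,\varphi)\in\mathcal F$. Since $D_R$ is unitary, the first bound in (F3) gives (A1). Choose local unit sections $s_j$ of the eigenlines. By (F3), their Gram matrix is $\mathrm{Id}+O(e^{-\epsilon R})$, and
\[
D_Rs_j=\Pi_jD_Rs_j+(D_R\Pi_j)s_j=\beta_js_j+O(e^{-\epsilon R})
\]
for some one-forms $\beta_j$. Differentiating $|s_j|^2=1$ shows that $\re\beta_j=O(e^{-\epsilon R})$. Also $\varphi^*=\sum_j\overline{\phi_j}\,\Pi_j+O(e^{-\epsilon R})$. The real part of $R(\zeta^{-1}\phi_j+\zeta\overline{\phi_j})$ is $t\re\phi_j$, so (A2) holds with
\begin{equation}\label{eq:expsmall}
B=O(Re^{-\epsilon R}).
\end{equation}

\medskip
Part (i) now follows from Case 2, (F2), and the connectedness of $\mathcal F$. In part (ii), use $(R,t)$ as coordinates. The parameter set becomes the convex region $1\le R\le t/2$, so each $S_k$ is connected. A sequence with $t\to\infty$ has a subsequence along which $R$ is bounded or tends to infinity. Case 1 applies to the former, because $R\zeta^{-1}=t-R\zeta$, and Case 2 applies to the latter.

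For part (iii), consider pairs $z=(a,b)$ of traceless $\mathrm{End}(E)$-valued forms of types $(0,1)$ and $(1,0)$, of H\"older class $C^{1,1/2}$. The connection $t\varphi+D_1+b+t^{-1}a$ has curvature
\[
F_{D_1}+Lz+t^{-1}G(z),\qquad\text{where}\quad Lz:=\bar\partial_Eb+[\varphi,a],\quad G(z):=D_1a+[a,b].
\]
Both $L$ and $G$ take values in the traceless two-forms of class $C^{0,1/2}$, and $G$ is Lipschitz on bounded sets. The operator $b\mapsto\bar\partial_Eb$ is Fredholm, and by Serre duality its cokernel is dual to the space of traceless holomorphic endomorphisms of $E$. Such an endomorphism annihilates all the forms $[\varphi,a]$ only if it commutes with $\varphi$, in which case it vanishes by stability. Hence $L$ has a bounded right inverse $L^+$.

The two given families correspond to pairs $z_0,z_1$ with $F_{D_1}+Lz_i=0$ and $G(z_i)=0$. Put $z_s:=(1-s)z_0+sz_1$. For $s\in[0,1]$ and $t\ge t_0$, the contraction mapping principle gives a unique solution $\eta$ in the unit ball of
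\[
\eta=-t^{-1}G(z_s+L^+\eta).
\]
It is continuous in $(s,t)$ and vanishes for $s=0,1$. The pairs $z_s+L^+\eta$ thus define flat connections, parametrized by $[0,1]\times[t_0,\infty)$, that join the two families. Case 1 shows that they form a connected family. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{thm:lead}}\label{app:lead}

In the frame $(s_j)$ of Case 2 above, the connection on the eigenline bundle is the diagonal part of \eqref{eq:ode}. The formula for $|\mathcal X_c(t)|$ therefore follows from \eqref{eq:expsmall}. In the first two steps below, $F$, $K$ and $V$ come from an arbitrary sequence in $\mathcal F\times[2,\infty)$ with $t\to\infty$, and an arbitrary nonprincipal ultrafilter. The value of $\epsilon>0$ may decrease from line to line.

\medskip\noindent\textbf{Step 1: $\mathcal X_c\sim X_c$ in $F$.}
Along a path of length at most $\delta$, Duhamel's formula and \eqref{eq:expsmall} show that the full transport differs from the diagonal transport by $O(e^{(C\delta-\epsilon)t})$. The diagonal entries of the latter have modulus at least $e^{-C\delta t}$. Fix $\delta<\epsilon/(2C)$. Then the flat sections equal to $s_1,\dots,s_n$ at a point form a split basis near that point, and along such paths they are equivalent to the diagonal transports of the $s_j$. So the diagonal transport represents the map $\tau$ of Section~\ref{sec:big}. Subdividing $c$ proves the claim.

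\medskip\noindent\textbf{Step 2: If $d\,\nu(f)=\int_c\xi$ for an integer $d\ge1$, then $f(\rho_t)^d/\mathcal X_c(t)=\kappa+O(e^{-\epsilon t})$ uniformly on $\mathcal F$, with $\kappa\ne0$ algebraic.}
Let $y\in F$ be the class of this quotient. It has $\av y=1$, and it is intrinsic by Step 1.

The residue field of $K$ is algebraic over $\Q$. Otherwise take $a_0\in K$ with $\av{a_0}=1$ and transcendental residue, so that every nonzero rational polynomial in $a_0$ has absolute value one. By \eqref{eq:count} there are $a_1,\dots,a_m\in K^\times$ for which the $\log\av{a_i}$ are independent over $\Q$. The dominance argument that gave \eqref{eq:count} then shows that $a_0,\dots,a_m$ are algebraically independent, which is impossible.

Divide \eqref{eq:cancel} by its largest coefficient. The result says that the residue of $y$ is algebraic over the residue field of $K$, and hence over $\Q$. So $\av{p(y)}<1$ for some monic rational polynomial $p$. Factoring $p$ over $\C$ gives an algebraic number $\kappa$ with
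\begin{equation}\label{eq:kappa}
\av{y-\kappa}<1,
\end{equation}
and $\kappa\ne0$ because $\av y=1$.

Consequently, every cluster value of $f(\rho_t)^d/\mathcal X_c(t)$ in the Riemann sphere, as $t\to\infty$ with $(E,\varphi)$ ranging over $\mathcal F$, is a nonzero algebraic number. The set of cluster values is a nested intersection of compact connected sets. It is thus connected and countable, so it is a single point $\kappa$. If the convergence were not uniformly exponential, there would be a sequence with $t_k\to\infty$ along which the error is at least $e^{-t_k/k}$. This contradicts \eqref{eq:kappa}.

\medskip\noindent\textbf{Step 3: One can take $d=1$.}
Since $\nu(f)\in\Gamma$, there are $d$ and $c$ as in Step 2. For large $t$ the maps $f(\rho_t)^d$ and $\mathcal X_c(t)$ from $\mathcal F$ to $\C^\times$ are then homotopic. The class of $\mathcal X_c(t)$ in $H^1(\mathcal F,\Z)$ is therefore divisible by $d$.

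We now identify this class. By (F1), the eigenline bundles fit together into the restriction of a Poincar\'e bundle to $\Sigma^\circ\times\mathcal F$. The winding number of $\mathcal X_c(t)$ along a loop $l$ in $\mathcal F$ is, up to a fixed sign, the degree of this bundle on the torus $c\times l$. The mixed K\"unneth component of the Chern class of the Poincar\'e bundle is the standard isomorphism $H_1(\Sigma,\Z)\cong H^1(\mathrm{Jac}(\Sigma),\Z)$. So the class of $\mathcal X_c(t)$ is $\pm\mathrm{res}(c)$, where
\[
\mathrm{res}:H_1(\Sigma,\Z)\cong H^1(\mathrm{Jac}(\Sigma),\Z)\longrightarrow H^1(\mathcal F,\Z)
\]
is restriction. This map is onto because $\mathcal F$ is a translate of a connected subtorus. Its kernel has rank $2g$, and contains the full preimages of cycles on $X$ because the norm map is constant on $\mathcal F$. These preimages therefore span the kernel over $\Q$, and so $\xi$ has zero periods on the kernel.

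We may thus write $\mathrm{res}(c)=d\cdot\mathrm{res}(c')$ for a loop $c'$ in $\Sigma^\circ$, and then $\int_{c'}\xi=d^{-1}\int_c\xi=\nu(f)$. Step 2, applied to $c'$ with $d=1$, proves the theorem. \qed

\end{document}
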